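# Generic kinks are asymptotically stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for an open and dense set of smooth double-well potentials $W$, the kink of $u_{tt}-u_{xx}+W'(u)=0$ is asymptotically stable under all small finite-energy perturbations. No symmetry is assumed, and the number of internal modes and the orders at which they radiate are arbitrary. For the sine-Gordon and $\phi^4$ equations with generic localized coefficients in the linear terms, we prove that every kink is either linearly unstable or asymptotically stable. This confirms a conjecture of Alammari and Snelson. We also prove asymptotic stability for every potential near $\phi^4$ whose kink has no threshold resonance. The proofs combine a stability criterion that needs no repulsivity with a proof that the nonlinear Fermi golden rule holds generically at every order.

## 1. Introduction

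Let $\mathcal W$ be the set of $W\in C^\infty([-1,1])$ such that
$$W>0\text{ on }(-1,1),\qquad W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0,$$
with the $C^\infty$ topology. Extend $W$ smoothly to $\mathbb R$ in any way and consider
$$u_{tt}-u_{xx}+W'(u)=0.\tag{1.1}$$
The kink $H$ solves $H'=\sqrt{2W(H)}$, $H(0)=0$. Write $\mathbf u=(u,u_t)$. For $|v|<1$ put $\Lambda=(1-v^2)^{-1/2}$ and $\mathbf H_v=(H(\Lambda x),-v\Lambda H'(\Lambda x))$.

We call the kink *asymptotically stable* if the following holds for every $|v_0|<1$. Whenever $\varepsilon=\|\mathbf u(0)-\mathbf H_{v_0}\|_{H^1\times L^2}$ is small enough, the solution is global, it stays within $C\varepsilon$ of the translates of $\mathbf H_{v_0}$, and there are $y\in C^1$ and $v_\infty$ such that
$$\dot y(t)\to v_\infty,\qquad \mathbf u(t,\cdot+y(t))\to\mathbf H_{v_\infty}\ \text{ in }H^1_{\rm loc}\times L^2_{\rm loc}\qquad(t\to\infty).\tag{1.2}$$

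We also study the variable-coefficient equation of Alammari and Snelson [AS],
$$u_{tt}-u_{xx}-b(x)u_x-c(x)u+F'(u)=0.\tag{1.3}$$
We take either $F=1-\cos u$ with vacua $(a_-,a_+)=(0,2\pi)$, or $F=\frac14(1-u^2)^2$ with $a_\pm=\pm1$. A kink of (1.3) is a static solution tending to $a_\pm$ at $\pm\infty$. Its asymptotic stability is defined as above, without translations or boosts.

### Previous results

Orbital stability for (1.1) is known [HPW, KMMV]. The main results on asymptotic stability in the energy space are the following.

* **Odd perturbations.** Kowalczyk, Martel and Muñoz [KMM1] treated $\phi^4$, and Snelson [Sn] a variable-speed version. Kowalczyk and Martel [KM] treated models with one internal mode, and Cuccagna and Maeda [CM] models with several. The last two works assume a Fermi golden rule and a repulsivity condition on a Darboux transform of the linearized operator.
* **General perturbations.** Kowalczyk, Martel, Muñoz and Van Den Bosch [KMMV] proved stability under a repulsivity condition that excludes internal modes. Chen, Li and Yang [CLY] allow one internal mode radiating at the second harmonic, assuming repulsivity and the golden rule. They verify these hypotheses for two perturbative families.

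The paper [CLY] also reports an independent preprint of Kowalczyk and Martel on moving kinks with several internal modes. I have not seen that preprint, and it may overlap with Theorems C and D below. For data in weighted spaces, see [CL, CDKP] and the references there.

The results listed above concern particular models, or assume conditions that were not known to hold on a dense set of models. For (1.3), Alammari and Snelson conjectured that a dense set of coefficients makes the sine-Gordon kink asymptotically stable. They also proposed the non-resonant variable-coefficient $\phi^4$ equation as a test case for stability without symmetry.

### New results

**Theorem A.** *There is an open and dense subset of $\mathcal W$ on which the kink of (1.1) is asymptotically stable.*

Let $\mathcal X$ be the Fréchet space of smooth pairs $(b,c)$ whose derivatives of all orders decay faster than every exponential. It is dense in $(L^1\cap C_0)^2$.

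**Theorem B.** *For each of the two choices of $F$ there is a residual, hence dense, set of $(b,c)\in\mathcal X$ for which every kink of (1.3) satisfies one of the following:*

1. *its linearized operator has a negative eigenvalue;*
2. *its linearized operator is strictly positive, and the kink is asymptotically stable.*

*In both cases, every solution that stays sufficiently close to the kink for all $t\ge0$ converges to it locally. Both cases occur for coefficients arbitrarily close to zero.*

The first case occurs on a nonempty open set of coefficients, so the conjecture has to be understood as a statement about linearly stable kinks.

**Theorem C.** *Every $W\in\mathcal W$ that is sufficiently close to $W_0=\frac12(1-u^2)^2$ and has no threshold resonance has an asymptotically stable kink. This includes $W_0+\frac s2(1-u^2)^3$ for all small $s\neq0$.*

The case $s>0$ is in [CLY]. The case $s<0$ has two internal modes and is left open there.

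These results do not cover the exact $\phi^4$ kink, which has a threshold resonance. Some exceptional set is necessary in Theorem A, because sine-Gordon has arbitrarily small wobbling kinks.

### Method

Sections 2 and 3 give a stability criterion. Its proof uses the refined profiles of [CM, CMS] and the large-scale virial method of [KMM2, KMMV]. It also uses a velocity corrected by conservation laws, an idea that appears in [CLY]. The usual second virial estimate, which is where repulsivity enters, is replaced by a compactness lemma for an ODE. This is related to the use of smoothing estimates in [CMMS].

Section 4 proves that the hypotheses of the criterion are generic. The main difficulty is the nonlinear Fermi golden rule [Si, SW]. It is known to be generic when the Taylor coefficients of the nonlinearity can be varied independently of the linear operator [BC]. That freedom is absent here. In (1.1), one function determines the kink, the linear operator and all the couplings, and in (1.3) the nonlinearity is fixed. We compute the first variation of the golden rule coefficient, expand it at spatial infinity, and find one exponential that cannot cancel.

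## 2. The stability criterion

Consider
$$u_{tt}-u_{xx}+f(x,u)=0\tag{2.1}$$
with $f$ smooth, and let $H$ be a static solution. Put
$$\mathfrak f(x,p)=f(x,H+p)-f(x,H),\quad f_l=\partial_u^lf(x,H),\quad V=f_1,\quad L=-\partial_x^2+V.$$
We assume that on $\mathbb R\times[-1,1]$ all derivatives of $\mathfrak f$ are bounded, and that those containing a $\partial_x$ decay exponentially in $x$. We also assume $V(\pm\infty)=m_\pm^2$ with $m_\pm>0$, and set $m=\min m_\pm$. There are two cases.

* **Free case:** (2.1) is (1.1) and $H$ is its kink. Then $\ker L$ is spanned by $Y_0=H'/\|H'\|_{L^2}$.
* **Pinned case:** $\ker L=\{0\}$. All translation and velocity parameters below are then set to zero, and $Y_0$ is omitted.

The first hypothesis is the absence of a threshold resonance.

**(H1)** The equation $L\phi=m^2\phi$ has no nonzero bounded solution.

Let $\lambda_1^2<\dots<\lambda_n^2$ be the eigenvalues of $L$ in $(0,m^2)$, with $\lambda_j>0$ and real normalized eigenfunctions $Y_j$. If $n=0$, the remaining hypotheses are empty. Otherwise let $N=\lfloor m/\lambda_1\rfloor+1$.

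**(H2)** $\lambda\cdot\nu\notin\{0,m_-,m_+\}$ for all $\nu\in\mathbb Z^n$ with $0<|\nu|\le2N$.

Here $|\nu|=\sum|\nu_j|$. Order $\mathbb N^n$ componentwise, with $0\in\mathbb N$. Let $\mathcal A=\{\alpha\in\mathbb N^n:\lambda\cdot\alpha<m\}$, and let $\mathcal R$ be the set of minimal elements of $\mathbb N^n\setminus\mathcal A$. Each $\gamma\in\mathcal R$ satisfies $2\le|\gamma|\le N$ and $\lambda\cdot\gamma>m$.

Write $[z^\alpha]$ for a Taylor coefficient. Starting from $\phi_{e_j}=Y_j$, define recursively for $|\alpha|\ge2$
$$G_\alpha=[z^\alpha]\,\mathfrak f\Big(x,\sum_{0<\beta<\alpha}z^\beta\phi_\beta\Big)\quad(\alpha\in\mathcal A\cup\mathcal R),\qquad (L-(\lambda\cdot\alpha)^2)\phi_\alpha=-G_\alpha\quad(\alpha\in\mathcal A).\tag{2.2}$$
These functions belong to the space $\mathcal S$ of smooth functions that decay exponentially with all derivatives. We use (H2) here, together with the Fredholm alternative: for $\mu<m^2$ and $G\in\mathcal S$, the equation $(L-\mu)\phi=G$ is solvable in $\mathcal S$ exactly when $G\perp\ker(L-\mu)$.

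The last hypothesis is the golden rule.

**(H3)** For each $\gamma\in\mathcal R$ there is a bounded solution of $Lg=(\lambda\cdot\gamma)^2g$ with $\int G_\gamma g\ne0$.

**Theorem D.** *Assume (H1)–(H3). If a solution of (2.1) satisfies*
$$\sup_{t\ge0}\inf_y\|\mathbf u(t,\cdot+y)-(H,0)\|_{H^1\times L^2}\le\delta$$
*with $\delta$ small enough, then (1.2) holds. Moreover, $H$ is asymptotically stable in the free case, and in the pinned case if $L>0$.*

## 3. Proof of Theorem D

For small $z\in\mathbb C^n$ put $\rho^2=\sum_{\gamma\in\mathcal R}|z^\gamma|^2$. Since $\mathcal R$ contains a multiple of each $e_j$, we have $|z|^N\lesssim\rho$. If $\alpha+\beta\notin\mathcal A\cup\mathcal R$, then $|z^\alpha\bar z^\beta|\lesssim|z|\rho$.

Fix $\sigma\in(0,1)$ so small that all the exponentially decaying coefficients used in this section are $O(e^{-3\sigma|x|})$. Primes denote $x$-derivatives, and $\|\cdot\|$ is the $L^2(\mathbb R)$ norm.

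### 3.1. An approximate solution

**Lemma 1.** *There are real polynomials $\Omega_j=\lambda_j+O(|z|^2)$ in $|z_1|^2,\dots,|z_n|^2$, and a real-valued polynomial*
$$P(z,x)=\sum_j(z_j+\bar z_j)Y_j+O(|z|^2)$$
*in $(z,\bar z)$ with coefficients in $\mathcal S$, with the following property. Put*
$$D=\sum_j\Omega_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j}),\qquad \operatorname{Res}=-D^2P-P''+\mathfrak f(x,P).$$
*For $\alpha+\beta\in\mathcal A\cup\mathcal R$, the coefficient of $z^\alpha\bar z^\beta$ in $\operatorname{Res}$ vanishes, except that the coefficients of $z^\gamma$ and $\bar z^\gamma$ equal $G_\gamma$ for $\gamma\in\mathcal R$.*

*Proof.* We construct $P=\sum z^\alpha\bar z^\beta\phi_{\alpha\beta}$, summed over $0\ne\alpha+\beta\in\mathcal A\cup\mathcal R$, by induction on the degree. The functions $\phi_{\alpha\beta}=\phi_{\beta\alpha}$ are real. The coefficient of $z^\alpha\bar z^\beta$ in $\operatorname{Res}$ is
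$$\big(L-(\lambda\cdot(\alpha-\beta))^2\big)\phi_{\alpha\beta}+\text{terms already determined}.$$
When $\alpha=\beta+e_j$ with $\beta\neq0$, there is also the term $-2\lambda_j\Omega_{j,\beta}Y_j$, where $\Omega_{j,\beta}$ is the coefficient of $|z^\beta|^2$ in $\Omega_j$. The case $\beta=\alpha+e_j$ is symmetric.

Take $\phi_{\alpha0}=\phi_\alpha$ for $\alpha\in\mathcal A$ and $\phi_{\gamma0}=0$ for $\gamma\in\mathcal R$. If $\alpha$ and $\beta$ are both nonzero, then both lie in $\mathcal A$, so $|\lambda\cdot(\alpha-\beta)|<m$. By (H2), the operator above is invertible unless $\alpha-\beta=\pm e_j$, or $\alpha=\beta$ in the free case. In the first situation, choose the new coefficient of $\Omega_j$ to satisfy the solvability condition.

In the second situation the solvability condition is automatic. With $U=H+P$,
$$\int\operatorname{Res}\,U'\,dx=-D\int (DU)\,U'\,dx .$$
The right side contains no monomial $|z^\alpha|^2$. The coefficients of $\operatorname{Res}$ at the proper divisors of $|z^\alpha|^2$ already vanish. Hence its coefficient at $|z^\alpha|^2$ is orthogonal to $H'$. ∎

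Next we boost this profile. For small $v$, let $X$ be the vector field $\dot z_j=i\Omega_jz_j/\Lambda$, and define
$$U_1(z,v,x)=(H+P)(e^{-i\Lambda vx\Omega}z,\Lambda x),\qquad U_2=(X-v\partial_x)U_1,\qquad \mathbf U=(U_1,U_2).$$
The Lorentz boost of $(H+P)(e^{it\Omega}z,x)$ is $U_1(e^{it\Omega/\Lambda}z,v,x-vt)$. Therefore
$$(X-v\partial_x)U_2-U_1''+f(x,U_1)=E:=\operatorname{Res}(e^{-i\Lambda vx\Omega}z,\Lambda x).\tag{3.1}$$
By Lemma 1 and Taylor's formula,
$$E=E_0+O\big((|z|+|v|)\rho\,e^{-3\sigma|x|}\big),\qquad E_0=\sum_{\gamma\in\mathcal R}(z^\gamma+\bar z^\gamma)G_\gamma.\tag{3.2}$$

In the free case, let $\mathcal E(\mathbf u)=\int(\frac12u_t^2+\frac12u_x^2+W(u))$ and $\mathcal P(\mathbf u)=\int u_tu_x$. Both are conserved.

**Lemma 2.** *In the free case, $\mathcal P(\mathbf U)+v\,\mathcal E(\mathbf U)=O(\rho)$.*

*Proof.* Let $\mathcal I$ consist of the smooth functions of $(z,v)$ whose Taylor coefficients at $z^\alpha\bar z^\beta$ vanish, for each $v$, whenever $\alpha+\beta\in\mathcal A$. This is an $X$-invariant ideal, its elements are $O(\rho)$, and $E(\cdot,x)\in\mathcal I$ for each $x$.

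Let $\mathcal C$ be the integral of $x$ times the energy density of $\mathbf U$. From (3.1),
$$X\mathcal E=\int EU_2,\qquad X\mathcal P=\int EU_1',\qquad X\mathcal C=-\mathcal P-v\mathcal E+\int xEU_2.$$
Thus $X^2\mathcal C\in\mathcal I$, and it suffices to show that $X\mathcal C\in\mathcal I$.

Split the Taylor series of $\mathcal C$ according to $\nu=\alpha-\beta$. On each part, $X$ acts as multiplication by $i\nu\cdot\Omega/\Lambda$. This multiplier is zero if $\nu=0$, and is an invertible power series if $0<|\nu|<N$, by (H2). The parts with $|\nu|\ge N$ contain no monomial with $\alpha+\beta\in\mathcal A$. Hence $X\mathcal C\in\mathcal I$. ∎

### 3.2. Modulation

At $(z,v)=0$, the derivatives of $\mathbf U$ in $\operatorname{Re}z_j$, $\operatorname{Im}z_j$, $v$ and $x$ are $(2Y_j,0)$, $(0,-2\lambda_jY_j)$, $(0,-H')$ and $(H',0)$. The implicit function theorem therefore gives $C^1$ parameters $z(t),v(t),y(t)$ such that
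$$\mathbf u(t,y+x)=\mathbf U(z,v,x)+\eta(t,x),\qquad \eta_1,\eta_2\perp Y_j\ \text{ for all }j,$$
and $|z|+|v|+\|\eta\|_{H^1\times L^2}\lesssim\delta$. Write $|\eta|^2=\eta_1^2+\eta_1'^2+\eta_2^2$ and
$$q^2=\rho^2+\int e^{-\sigma|x|}|\eta|^2,\qquad \ell^2=\rho^2+\int e^{-2\sigma|x|}\eta_1^2 .$$
Then $\ell\le q\lesssim\delta$. Our aim is to show $\int_0^\infty q^2\,dt\lesssim\delta^2$.

Let $\Phi(t,x,p)=\int_0^p[f(x,U_1+s)-f(x,U_1)]\,ds$. Below, $\Phi$ and $\Phi_p$ are evaluated at $p=\eta_1$. The equations for $\eta$ are
$$\dot\eta_1=\eta_2+\dot y\eta_1'-M_1,\qquad \dot\eta_2=\eta_1''-\Phi_p+\dot y\eta_2'-E-M_2,\tag{3.3}$$
where
$$M=d_z\mathbf U\,(\dot z-Xz)+\dot v\,\partial_v\mathbf U-(\dot y-v)\partial_x\mathbf U.$$
We have $\Phi_p=V\eta_1+O(\delta|\eta_1|)$. Projecting (3.3) onto the $Y_j$ gives
$$|\dot z-Xz|+|\dot v|+|\dot y-v|\lesssim\rho+\delta q.\tag{3.4}$$

Define
$$\mathsf e=\tfrac12\eta_2^2+\tfrac12\eta_1'^2+\Phi,\qquad \mathsf p=\eta_1'\eta_2,\qquad \mathsf s=\mathsf e-2\Phi.$$
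From (3.3) we obtain, in the sense of distributions,
$$\begin{aligned}\partial_t\mathsf e&=(\mathsf p+\dot y\,\mathsf e)'+r_1,\qquad \partial_t\mathsf p=(\mathsf s+\dot y\,\mathsf p)'+r_2,\\ \partial_t(\eta_1\eta_2)&=\eta_2^2-\eta_1'^2-\eta_1\Phi_p+(\eta_1\eta_1'+\dot y\eta_1\eta_2)'+r_3.\end{aligned}\tag{3.5}$$
These identities extend from smooth solutions to energy solutions by approximation. The remainders contain two kinds of terms: products of $M_1,M_1',M_2$ or $E$ with $O(|\eta|)$, and the explicit $t$- and $x$-derivatives of $\Phi$, which are $O(e^{-3\sigma|x|}\eta_1^2)$. Hence
$$\int(1+|x|)|r_i|\,dx\lesssim\ell q+\delta q^2.\tag{3.6}$$

In the free case, define the corrected velocity
$$\tilde v=-\frac{\mathcal P(\mathbf u)-\int\mathsf p}{\mathcal E(\mathbf u)-\int\mathsf e}.$$
The numerator is $\mathcal P(\mathbf U)+O(q)$. The denominator is $\mathcal E(\mathbf U)+O(q)$, which is close to $\|H'\|^2$. Lemma 2 and (3.4)–(3.6) give
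$$|\tilde v-v|+|\tilde v-\dot y|\lesssim q,\qquad |\dot{\tilde v}|\lesssim q^2.\tag{3.7}$$
In the pinned case set $\tilde v=0$.

### 3.3. The virial estimate

For $A\ge1$ let $\chi=(\cosh x)^{-1/A}$ and $Z^2=\int\chi^4|\eta|^2$. Constants without a subscript are independent of $A$. All constants are independent of $T$ and $\delta$.

**Lemma 3.** *If $\delta$ is small enough depending on $A$, then for all $T>0$,*
$$\int_0^TZ^2\le C_A\Big(\delta^2+\int_0^Tq^2\Big),\qquad \int_0^T\!\!\int_{-A}^A\eta_1'^2\le C\int_0^Tq^2+C_A\delta^2.\tag{3.8}$$
*Moreover, for small $\delta$,*
$$\int_0^Tq^2\le C\Big(\delta^2+\int_0^T\ell^2\Big).\tag{3.9}$$

*Proof.* Call a function of time *negligible* if it has the form
$$\tfrac d{dt}O_A(\delta^2)+O_A\big(\delta(q^2+Z^2)\big).$$
By (3.7), this class is stable under multiplication by smooth functions of $\tilde v$. Write $a\equiv b$ if $a-b$ is negligible, and $a\preceq b$ if $a\le Cb$ up to a negligible term.

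By Cauchy–Schwarz, $\int\chi^2|\eta|^2\lesssim\delta Z$. So in integrals with weight $\chi^2$ we may replace $\dot y$ by $\tilde v$ at a negligible cost. Put
$$\theta=1-\tilde v^2,\qquad Q=\eta_1'+\tilde v\eta_2,\qquad w=\chi Q+\theta\chi'\eta_1,\qquad Z_3=\int\chi^2|\eta_1|^3.$$
Let $h(p)$ be $p^2$ or $|p|^3$, and let $g(x)$ satisfy $|g|+|g'|\lesssim\chi^2$. Differentiating $\tilde v\int g\,h(\eta_1)$ in time gives
$$\int g\,h'(\eta_1)\,Q\equiv-\theta\int g'\,h(\eta_1).\tag{3.10}$$

*Step 1: the virial identity.* Let $\Theta=\int_0^x\chi^2$, so that $|\Theta|\le\min(|x|,CA)$. Set
$$I=\int\Theta\,(\mathsf p+\tilde v\,\mathsf e)+\frac\theta2\int\chi^2\eta_1\eta_2=O_A(\delta^2).$$
We use (3.5)–(3.7) and the identity
$$\mathsf s+2\tilde v\,\mathsf p+\tilde v^2\mathsf e=Q^2+\theta\big(\tfrac12\eta_2^2-\tfrac12\eta_1'^2-\Phi\big).$$
They give
$$0\equiv\dot I\equiv-\int\chi^2Q^2-\theta\int\chi\chi'\eta_1Q+\theta\int\chi^2\big(\Phi-\tfrac12\eta_1\Phi_p\big)+O(\ell q).$$
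The third integral is $O(Z_3)$. By (3.10) with $g=\chi\chi'$,
$$\int\chi^2Q^2+\theta\int\chi\chi'\eta_1Q\equiv\|w\|^2+\frac{\theta^2}2\int(\chi\chi''-\chi'^2)\eta_1^2 .$$
Since $\chi\chi''-\chi'^2=-A^{-1}\chi^2\operatorname{sech}^2x$, we conclude that
$$\|w\|^2\preceq\ell q+Z_3.\tag{3.11}$$

*Step 2: weighted Poincaré inequalities.* Apply (3.10) with $g=\chi^a\tanh x$ and $h=|p|^b$, and substitute $Q=w/\chi+\theta A^{-1}\eta_1\tanh x$. The result is
$$\frac{a-b}A\int\chi^a|\eta_1|^b\tanh^2x\equiv\int\chi^a|\eta_1|^b\operatorname{sech}^2x+\frac b\theta\int\chi^{a-1}|\eta_1|^{b-2}\eta_1\,w\tanh x .$$
Recall that $\tanh^2=1-\operatorname{sech}^2$ and $\|\eta_1\|_\infty\lesssim\delta$.

The choice $(a,b)=(2,3)$ gives $Z_3\preceq A(\delta Z_3)^{1/2}\|w\|$, hence $Z_3\preceq A^2\delta\|w\|^2$. For small $\delta$, (3.11) becomes $\|w\|^2\preceq\ell q$.

The choice $(a,b)=(4,2)$ gives $\|\chi^2\eta_1\|^2\preceq A\ell^2+A\|\chi^2\eta_1\|\|w\|$, hence $\|\chi^2\eta_1\|^2\preceq A^2\ell q$.

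*Step 3: conclusion.* Since $|\chi^2Q|\le|w|+A^{-1}|\chi^2\eta_1|$ and $\eta_1'=Q-\tilde v\eta_2$, we get
$$\int\chi^4\eta_1'^2\preceq\ell q.$$
Testing the third identity of (3.5) against $\chi^4$ gives $\int\chi^4\eta_2^2\preceq\int\chi^4(\eta_1'^2+\eta_1^2)+\ell q$. Hence
$$Z^2\preceq A^2\ell q.$$
Integrate the last two displays in time and absorb the terms containing $C_A\delta$. Since $\chi\ge e^{-|x|/A}$, this proves (3.8).

For $A=4/\sigma$ we have $q^2\le\ell^2+Z^2$. Then $\int_0^Tq^2\lesssim\delta^2+\int_0^T\ell q$, which implies (3.9). ∎

### 3.4. Closing the estimate

Let $\Pi$ be the orthogonal projection onto the complement of the $Y_j$. For $\iota=(\gamma,\pm)\in\mathcal R\times\{\pm\}$, put $\omega_\iota=\pm\lambda\cdot\gamma$ and $G_\iota=G_\gamma$. By (H2), the numbers $\omega_\iota$ are distinct.

**Lemma 4.** *For all $K,\epsilon>0$ there is $A\ge1$ with the following property. For every real $|\omega|\le K$, every complex-valued $w\in H^1(\mathbb R)$ with $\Pi w=w$, and all complex numbers $\zeta_\iota$,*
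$$\begin{aligned}\|e^{-\sigma|x|}w\|+|\zeta|\le{}&\epsilon\Big(\|w'\|_{L^2(-A,A)}+\|e^{-\sigma|x|/2}w\|\Big)\\&+A\Big(\Big\|(L-\omega^2)w+\sum_\iota\zeta_\iota\Pi G_\iota\Big\|_{H^{-1}(-A,A)}+\sum_\iota|\omega-\omega_\iota||\zeta_\iota|\Big).\end{aligned}$$

*Proof.* Suppose not. Take counterexamples with $A\to\infty$ and left side equal to $1$. They are bounded in $H^1_{\rm loc}$ and in the norm $\|e^{-\sigma|x|/2}\cdot\|$, so a subsequence converges in the norm $\|e^{-\sigma|x|}\cdot\|$. The limit $(w,\zeta)$ is nonzero and satisfies, for some real $\omega$,
$$w'\in L^2(\mathbb R),\quad w\perp Y_j,\quad (L-\omega^2)w=-\sum_\iota\zeta_\iota\Pi G_\iota,\quad(\omega-\omega_\iota)\zeta_\iota=0.$$

Suppose $\zeta_\iota\ne0$. Then $\omega=\omega_\iota$ and the other components of $\zeta$ vanish. Take $g$ from (H3). It is orthogonal to the $Y_j$. Let $\xi_R=\xi(x/R)$, where $\xi\in C_c^\infty$ equals $1$ near $0$. Since $|w(x)|\lesssim1+|x|^{1/2}$,
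$$-\zeta_\iota\int\xi_R\,g\,\Pi G_\iota=\int g\,(2\xi_R'w'+\xi_R''w)=O(R^{-1/2}).$$
Letting $R\to\infty$ contradicts (H3). Hence $\zeta=0$ and $Lw=\omega^2w$.

If $|\omega|>m$, every nonzero solution is asymptotic to a nonzero combination of plane waves at an end where $m_\pm=m$. This is incompatible with $w'\in L^2$. If $|\omega|\le m$, the condition $w'\in L^2$ excludes linear and exponential growth, so $w$ is bounded. Then $w=0$, by (H1) if $|\omega|=m$ and by orthogonality if $|\omega|<m$. Thus $(w,\zeta)=0$, a contradiction. ∎

Fix $K\ge1$ and $\epsilon>0$, and take $A$ from Lemma 4. Let $\zeta_{\gamma,+}=z^\gamma$ and $\zeta_{\gamma,-}=\bar z^\gamma$. Since $|\gamma|\ge2$, (3.4) gives
$$\dot\zeta_\iota=i\omega_\iota\zeta_\iota+O(\delta q).$$
The projection $\Pi$ annihilates the derivatives of $\mathbf U$ at $(z,v)=0$ that occur in $M$, so $\|\Pi M\|\lesssim\delta q$. Applying $\Pi$ to (3.3) and using (3.2), we find
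$$\dot\eta_1=\eta_2+h_1,\qquad\dot\eta_2=-L\eta_1-\sum_\iota\zeta_\iota\Pi G_\iota+h_2,$$
where $\|h_1\|_{L^2(-A,A)}+\|h_2\|_{H^{-1}(-A,A)}\lesssim\delta(q+Z)$.

Write $\hat a(\omega)=\int_0^Te^{-i\omega t}a(t)\,dt$. The boundary terms at $t=0$ and $t=T$ are $O(\delta)$. Hence
$$(L-\omega^2)\hat\eta_1+\sum_\iota\hat\zeta_\iota\Pi G_\iota=\hat h_2+i\omega\hat h_1+O_{L^2}\big((1+|\omega|)\delta\big).$$
Likewise, $(\omega-\omega_\iota)\hat\zeta_\iota$ is $O(\delta)$ plus the transform of a function that is $O(\delta q)$.

Apply Lemma 4 to $(\hat\eta_1(\omega),\hat\zeta(\omega))$, square, and integrate over $|\omega|\le K$. Plancherel's theorem and (3.8) give
$$\int_{|\omega|\le K}\big(\|e^{-\sigma|x|}\hat\eta_1\|^2+|\hat\zeta|^2\big)d\omega\le C\epsilon^2\int_0^Tq^2+C_{A,K}\,\delta^2\Big(1+\int_0^Tq^2\Big).$$
Since $\|e^{-\sigma|x|}\dot\eta_1\|+|\dot\zeta|\lesssim q$, the same integral over $|\omega|>K$ is at most $CK^{-2}\int_0^Tq^2+C\delta^2$. Together with (3.9), this gives
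$$\int_0^Tq^2\le\big(C\epsilon^2+CK^{-2}+C_{A,K}\delta^2\big)\int_0^Tq^2+C_{A,K}\delta^2.$$
The constant $C$ does not depend on $A$. Choose $\epsilon$ small and $K$ large, which fixes $A$, and then take $\delta$ small. We obtain
$$\int_0^\infty q^2\,dt\lesssim\delta^2.$$

The function $\rho^2+\int\operatorname{sech}(\sigma x)(\mathsf e-\Phi+\eta_1^2)$ is comparable to $q^2$. Its time derivative is bounded, by (3.3)–(3.6). Hence $q\to0$, so $z\to0$ and $\eta\to0$ locally. By (3.7), $\tilde v$ converges, and $v$ and $\dot y$ have the same limit. This proves (1.2).

### 3.5. Small data and arbitrary velocities

In the pinned case with $L>0$, the conserved energy is coercive near $(H,0)$. Small initial perturbations therefore stay small, and the preceding argument applies.

In the free case we use orbital stability [KMMV, Theorem 1]: for small $\varepsilon$, data $\varepsilon$-close to $\mathbf H_{v_0}$ give a global solution that stays $C\varepsilon$-close to its translates. This settles $v_0=0$.

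For $v_0\ne0$ we pass to the rest frame. Let $w$ be the difference between $u$ and the travelling kink with data $\mathbf H_{v_0}$. Let $\mathsf e$ be the energy density of $w$ relative to this kink, defined as in §3.2. On the lines $t=\tau x$, with $\tau$ between $0$ and $v_0$, the kink is exponentially close in $|x|$ to its vacua. So for suitable $C_1,\sigma_1>0$, and as long as $w$ is small, the density $\tilde{\mathsf e}=\mathsf e+C_1e^{-\sigma_1|x|}w^2$ satisfies there
$$\tilde{\mathsf e}\simeq w_t^2+w_x^2+w^2,\qquad|\partial_t\tilde{\mathsf e}-\partial_x(w_tw_x)|\lesssim e^{-\sigma_1|x|}\tilde{\mathsf e}.$$
The flux $\mathcal F(\tau)=\int(\tilde{\mathsf e}+\tau w_tw_x)(\tau x,x)\,dx$ therefore obeys $|\mathcal F'|\lesssim\mathcal F$. Gronwall's inequality and a continuity argument give $\mathcal F(v_0)\lesssim\varepsilon^2$. This holds first for smooth compactly supported perturbations, and then in general by approximation.

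Thus the Lorentz transform of $u$ starts $O(\varepsilon)$-close to $(H,0)$, and so satisfies (1.2). Its spacetime translates along the curve $x=y(t)$ then converge to a travelling kink in the energy norm on every bounded spacelike segment, by the local energy inequality. The curve is timelike and its velocity converges. Transforming back gives (1.2) for $u$. This proves Theorem D. ∎

## 4. The hypotheses are generic

We treat (1.1) and (1.3) together. To put (1.3) in the form (2.1), let $r=\exp(-\frac12\int_x^\infty b)$ and take $ru$ as the unknown. Then
$$f(x,u)=c_0u+rF'(u/r),\qquad c_0=r''/r-c,$$
and $H$ denotes $r$ times the kink. Kinks converge exponentially to the nondegenerate vacua, so the assumptions of §2 on $\mathfrak f$ hold. Small compactly supported changes of $(r,c_0)$ correspond to small compactly supported changes of $(b,c)$.

For (1.3) we first work near a pair $(b,c)$ and a kink with $\ker L=\{0\}$. By the implicit function theorem, this kink continues uniquely to nearby coefficients.

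**Proposition 5.** *Conditions (H1)–(H3) hold on an open dense subset of $\mathcal W$. They also hold for an open dense set of coefficients along each such local branch of kinks of (1.3).*

By reflection we may assume $m_+=m$ at the parameter under consideration.

We use the standard theory of Jost solutions, which follows from their Volterra equations; see [AS, Appendix A]. They depend continuously on the exponentially decaying part of the potential and on the spectral parameter, up to and including the threshold. They are differentiable in the potential. Away from the thresholds they are also differentiable in the spectral parameter, and that derivative costs one power of $x$. Simple eigenfunctions and resolvents below $m^2$ depend smoothly on these data in norms with a small exponential weight.

### 4.1. Openness

Condition (H1) says that the Wronskian of the two Jost solutions at $m^2$ is nonzero, so it is open. It also prevents eigenvalues from approaching $m^2$. Hence $n$ is locally constant and $\lambda$ is continuous. It follows that (H2) is open, and that $N$, $\mathcal A$ and $\mathcal R$ are locally constant where it holds.

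For $\gamma\in\mathcal R$, let $g$ be the Jost solution of $Lg=(\lambda\cdot\gamma)^2g$ normalized at $-\infty$. The bounded solutions are spanned by $g$ and $\bar g$, and $G_\gamma$ is real. So (H3) says that
$$\Gamma_\gamma:=\int G_\gamma g\ne0\qquad\text{for all }\gamma\in\mathcal R,$$
which is an open condition.

It remains to prove density. For (1.3) we may assume that $b$ and $c$ have compact support. Put $a=a_+$, and fix $x_0$ so large that, on $(x_0,\infty)$, we have $r=1$ and $c_0=0$, and $H$ is close to $a$. For (1.1) take $x_0=0$. In the rest of this section a dot denotes $d/ds$ at $s=0$ along a deformation. All our deformations preserve $m_\pm$.

### 4.2. The spectral conditions

We have
$$2\lambda_j\dot\lambda_j=\int\dot V\,Y_j^2.\tag{4.1}$$
If $R$ is a threshold resonance, the derivative of the threshold Wronskian is a nonzero multiple of $\int\dot VR^2$. We claim that, among the deformations below,

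* some deformation has $\int\dot VR^2\ne0$;
* for each nontrivial real combination $\Xi=\sum_{j\ge1} c_jY_j^2$, some deformation has $\int\dot V\Xi\neq0$.

Note that $Y_j^2$ is asymptotic at $+\infty$ to a nonzero multiple of $e^{-2\kappa_jx}$. The numbers $\kappa_j=(m^2-\lambda_j^2)^{1/2}$ are distinct and smaller than $m$.

*Equation (1.3).* Keep $H$ fixed and set $r_s=r+sh$ with $h\in C_c^\infty(x_0,\infty)$. Choose $c_0$ so that $H$ remains static. On $(x_0,\infty)$ we then have
$$V_s=H''/H+\Upsilon(H/r_s),\qquad\Upsilon(u)=F''(u)-F'(u)/u.$$
Here $\Upsilon'(a)=-1/(2\pi)$ for sine-Gordon and $\Upsilon'(a)=4$ for $\phi^4$. So $\dot V=-H\Upsilon'(H)h$ is an arbitrary element of $C_c^\infty(x_0,\infty)$. Neither $R^2$ nor $\Xi$ vanishes identically on this half-line, and the claim follows.

*Equation (1.1).* Put $Y=H'$. For $h\in C_c^\infty(\mathbb R)$, define $H_s$ by $H_s'=C_se^{sh}Y$ and $H_s(\pm\infty)=\pm1$, which determines the constant $C_s$. Define $W_s$ by
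$$W_s(H_s)=\tfrac12(H_s')^2.\tag{4.2}$$
Near each vacuum, $W_s$ is a rescaling of $W$ that preserves $W''(\pm1)$. Thus $W_s\to W$ in $\mathcal W$.

Since $V_s=H_s'''/H_s'$, we have $\dot V=Y^{-2}(Y^2h')'$. If $\int\dot V\Xi=0$ for all $h$, then
$$Y^2(\Xi/Y^2)'=\Xi'-2\Xi\,Y'/Y\quad\text{is constant}.$$
By decay, the constant is zero. Then $\Xi$ is a multiple of $Y^2$, which contradicts the decay rates.

With $R^2$ in place of $\Xi$, the same expression tends to $2m_+R(+\infty)^2>0$ at $+\infty$ and to $-2m_-R(-\infty)^2\le0$ at $-\infty$. So it is not constant. This proves the claim.

The first part of the claim shows that (H1) is dense. By the second part and (4.1), the map from a suitable $n$-parameter family of deformations to $\lambda\in\mathbb R^n$ is a submersion. Hence
$$\text{an arbitrarily small deformation moves }\lambda\text{ off any given null set.}\tag{4.3}$$
In particular, we can arrange (H2).

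### 4.3. The variation of the golden rule coefficient

Assume (H1) and (H2), and fix $\gamma\in\mathcal R$. Since $\mathcal R$ is finite and the conditions are open, it suffices to achieve $\Gamma_\gamma\ne0$ by an arbitrarily small deformation. Put
$$d=|\gamma|,\qquad k=\big((\lambda\cdot\gamma)^2-m^2\big)^{1/2},\qquad\kappa(\alpha)=\big(m^2-(\lambda\cdot\alpha)^2\big)^{1/2}\quad(\alpha\in\mathcal A),$$
and write $\alpha\cdot\kappa=\sum_j\alpha_j\kappa_j$. We first arrange the following condition.

**(G)** If $\gamma=\alpha^1+\dots+\alpha^l$ with $\alpha^i\in\mathcal A\setminus\{0\}$ not all unit vectors, then $\gamma\cdot\kappa-\sum_i\kappa(\alpha^i)\notin m\mathbb Z$.

This difference is analytic in $\lambda$ on a convex domain that contains the given $\lambda$ and the origin. Its quadratic Taylor term at the origin is
$$\frac1{2m}\Big(\sum_i(\lambda\cdot\alpha^i)^2-\sum_j\gamma_j\lambda_j^2\Big),$$
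which is positive when all $\lambda_j>0$. So the difference is not constant, and (G) can be arranged by (4.3).

For (1.3) we also arrange $\beta_\gamma(\lambda)\ne0$. Here $\beta_\gamma$ is an analytic function of $\lambda$ alone, which is defined in §4.6 and shown there not to vanish identically.

Suppose that $\Gamma_\gamma=0$ after these preparations. We will find a deformation with $\dot\Gamma_\gamma\ne0$.

First, the equation $(L-(\lambda\cdot\gamma)^2)\phi_\gamma=-G_\gamma$ now has a solution in $\mathcal S$. Indeed, take the solution that decays at $+\infty$. Since $\Gamma_\gamma=0$, its Wronskian with every bounded homogeneous solution tends to zero at $-\infty$. This forces it to decay there as well. Put
$$P=\sum_{0<\alpha\le\gamma}z^\alpha\phi_\alpha,\qquad \mathcal M=\partial_p\mathfrak f(x,P)-V.$$
The Taylor series of $\mathcal M$ in $z$ has no constant term.

Next we construct an adjoint solution $\Psi=\sum_{0\le\alpha<\gamma}z^\alpha\psi_\alpha$. Set $\psi_0=g$. For $0<\alpha<\gamma$, choose $\psi_\alpha\in\mathcal S$ recursively so that
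$$\big(L-(\lambda\cdot(\gamma-\alpha))^2\big)\psi_\alpha+[z^\alpha](\mathcal M\Psi)\ \begin{cases}\in\mathbb CY_j&\text{if }\gamma-\alpha=e_j,\\=0&\text{otherwise.}\end{cases}\tag{4.4}$$
This is possible by (H2) and the Fredholm alternative, because $\gamma-\alpha\in\mathcal A\setminus\{0\}$.

Consider a deformation that changes the $f_l$ only on a compact set. Differentiating the equation for $\phi_\alpha$ gives, for $0<\alpha<\gamma$,
$$(L-(\lambda\cdot\alpha)^2)\dot\phi_\alpha+[z^\alpha]\big(\mathcal M\dot P+\dot{\mathfrak f}(x,P)\big)-2(\lambda\cdot\alpha)(\dot\lambda\cdot\alpha)\phi_\alpha=0,\tag{4.5}$$
where $\dot P=\sum_{0<\alpha<\gamma}z^\alpha\dot\phi_\alpha$.

To compute $\int G_\gamma\dot g$, substitute $G_\gamma=-(L-(\lambda\cdot\gamma)^2)\phi_\gamma$, integrate by parts, and use the differentiated equation for $g$. This is legitimate because $\dot g$ grows at most linearly. We get
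$$\dot\Gamma_\gamma=\int g\,\Big\{[z^\gamma]\big(\mathcal M\dot P+\dot{\mathfrak f}(x,P)\big)-2(\lambda\cdot\gamma)(\dot\lambda\cdot\gamma)\phi_\gamma\Big\}.$$
Add to this the integrals of (4.5) against $\psi_{\gamma-\alpha}$. All terms containing $\dot\phi_\alpha$ cancel, by (4.4) and $\int\dot Y_jY_j=0$. Using (4.1), we obtain
$$\dot\Gamma_\gamma=\sum_{l=1}^d\frac1{l!}\int\dot f_l\,[z^\gamma](\Psi P^l)-\sum_{j=1}^nc_j\int\dot f_1Y_j^2,\tag{4.6}$$
with constants $c_j$ that do not depend on the deformation.

We now take $H_s=H+sh$ with $h\in C_c^\infty(x_0,\infty)$, and adjust the equation so that $H_s$ is static. Then $\dot f_l=\mathcal T_lh$ for certain differential operators $\mathcal T_l$.

* For (1.1), define $W_s$ by (4.2). With $Y=H'$ we have $\dot W(H)=Yh'-Y'h$, so
$$\mathcal T_l=(Y^{-1}\partial_x)^{l+1}(Y\partial_x-Y')+f_{l+1}.\tag{4.7}$$
* For (1.3), keep $r$ fixed and take $c_0=(H_s''-F'(H_s))/H_s$ on $(x_0,\infty)$. Then
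$$\mathcal T_1=F'''(H)+H^{-1}(\partial_x^2-V),\qquad\mathcal T_l=F^{(l+2)}(H)\quad(l\ge2).\tag{4.8}$$

Suppose, for a contradiction, that $\dot\Gamma_\gamma=0$ for every $h$. Writing $\mathcal T_l^*$ for the formal transpose, (4.6) gives
$$\sum_{l=1}^d\frac1{l!}\,\mathcal T_l^*\,[z^\gamma](\Psi P^l)=\mathcal T_1^*\sum_jc_jY_j^2\qquad\text{on }(x_0,\infty).\tag{4.9}$$

### 4.4. Expansions at infinity

Say that a function *has an expansion* if, for every $M$, it is a finite linear combination of terms $x^je^{-\nu x}$, $\nu\in\mathbb C$, plus a remainder that is $O(e^{-Mx})$ with all its derivatives as $x\to+\infty$. The coefficients are unique. The numbers $\nu$ that occur are the *exponents* of the function. Expansions can be multiplied and differentiated.

On $(x_0,\infty)$, $H$ is a smooth function of $e^{-mx}$ up to $e^{-mx}=0$. This follows by integrating the first-order equation $H'^2=2W(H)$, respectively $H'^2=2F(H)$. So $H$ and the $f_l$ have expansions with exponents in $m\mathbb N$.

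**Lemma 6.** *If $(L-\mu)w=G$ and $G$ has an expansion, then $w$ has an expansion. Every exponent of $w$ lies in $\nu+m\mathbb N$, where $\nu$ is either an exponent of $G$, or an exponent of $w$ with $\nu^2=m^2-\mu$.*

*Proof.* The function $w$ grows at most exponentially and satisfies
$$(-\partial_x^2+m^2-\mu)w=G-(V-m^2)w.$$
Since $V-m^2=O(e^{-mx})$, each application of variation of constants improves the order of the expansion by at least $m/2$. This proves existence.

Let $\nu'$ be an exponent of $w$, and let $\nu=\nu'-jm$ be an exponent of $w$ with $j\in\mathbb N$ maximal. Then $(V-m^2)w$ has no term with exponent $\nu$. So either $G$ has such a term, or $\nu^2=m^2-\mu$. ∎

For $\alpha\le\gamma$ define
$$\Sigma_\alpha=\Big\{\sum_i\kappa(\alpha^i)+jm\ :\ \alpha=\sum_i\alpha^i,\ \ \alpha^i\in\mathcal A\setminus\{0\},\ \ j\in\mathbb N\Big\}.$$
Lemma 6 and induction give two facts.

* The exponents of the decaying function $\phi_\alpha$ lie in $\Sigma_\alpha$.
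* The non-real exponents of $\psi_\alpha$ lie in $\Sigma_\alpha\pm ik$.

The coefficient of $e^{-\kappa_jx}$ in $Y_j$ is nonzero. Replacing $g$ by $\bar g$ if necessary, we may assume that the coefficient of $e^{ikx}$ in $g$ is nonzero. Put
$$\nu_*=\gamma\cdot\kappa-ik.$$
The right side of (4.9) has only real exponents. We will show that the left side has a non-real one.

### 4.5. The contradiction for (1.1)

We have $Y\sim C_0e^{-mx}$ with $C_0>0$. By (4.7), $\mathcal T_l^*$ maps a term with exponent $\nu$ to terms with exponents in $\nu-lm+m\mathbb N$. More precisely,
$$\mathcal T_l^*e^{-\nu x}=C_0^{-l}\,\big(\nu-(l-1)m\big)\prod_{i=1}^{l+1}(\nu-im)\;e^{-(\nu-lm)x}+\text{higher terms},$$
where $i$ in the product is an integer index. The displayed coefficient is nonzero whenever $\nu$ is not real.

The term $l=d$ of (4.9) is $\mathcal T_d^*\big(g\prod_jY_j^{\gamma_j}\big)/\gamma!$. It therefore has the exponent $\nu_*-dm$.

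If a term with $l<d$ had this exponent, then for some decomposition of $\gamma$ and some $j\ge0$ we would have
$$\gamma\cdot\kappa-\sum_i\kappa(\alpha^i)=(d-l+j)m.$$
The right side is a positive multiple of $m$. For the decomposition into unit vectors the left side is zero, and every other decomposition is excluded by (G). So the exponent $\nu_*-dm$ does not cancel, and (4.9) is false.

### 4.6. The contradiction for (1.3)

By (4.8), the left side of (4.9) is
$$[z^\gamma]\big(\Psi\,(F''(H+P)-F''(H))\big)+(\partial_x^2-V)\big(H^{-1}[z^\gamma](\Psi P)\big).\tag{4.10}$$
We compute its coefficient of $e^{-\nu_*x}$.

Let $A_\alpha$ be the coefficient of $e^{-(\alpha\cdot\kappa)x}$ in $\phi_\alpha$, and let $B_\alpha$ be the coefficient of $e^{-(\alpha\cdot\kappa-ik)x}$ in $\psi_\alpha$. Condition (G) also holds for every $\alpha\le\gamma$, as one sees by completing a decomposition of $\alpha$ with unit vectors. Consequently, a product contributes to these coefficients only through the corresponding coefficients of its factors and the constant terms of $H$ and the $f_l$.

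With $\mathsf A=a+\sum A_\alpha z^\alpha$ and $\mathsf B=\sum B_\alpha z^\alpha$, the equations for $\phi_\alpha$ and $\psi_\alpha$ therefore give
$$\big((\alpha\cdot\kappa)^2+(\alpha\cdot\lambda)^2-m^2\big)A_\alpha=[z^\alpha]\big(F'(\mathsf A)-m^2(\mathsf A-a)\big),\tag{4.11}$$
$$\big((\alpha\cdot\kappa-ik)^2+((\gamma-\alpha)\cdot\lambda)^2-m^2\big)B_\alpha=[z^\alpha]\big((F''(\mathsf A)-m^2)\mathsf B\big).\tag{4.12}$$
The factor on the left of (4.11) is positive for $|\alpha|\ge2$, because the vectors $(\kappa_j,\lambda_j)$ have length $m$ and lie in the first quadrant. The factor in (4.12) has imaginary part $-2k\,\alpha\cdot\kappa$, which is nonzero for $\alpha\ne0$. In particular, by induction, no powers of $x$ accompany these exponentials.

Use (4.12) with $\alpha=\gamma$ to define $B_\gamma$, and include this term in $\mathsf B$. The coefficient of $e^{-\nu_*x}$ in (4.10) is then
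$$\frac{\nu_*^2-m^2}a\,[z^\gamma](\mathsf A\mathsf B)=\frac{\nu_*^2-m^2}a\,B_0\prod_jA_{e_j}^{\gamma_j}\cdot\beta_\gamma(\lambda).$$
Here $\beta_\gamma(\lambda)$ is defined as the value of $[z^\gamma](\mathsf A\mathsf B)$ when (4.11) and (4.12) are solved with $B_0=A_{e_j}=1$. All the other factors are nonzero. So (4.9) is false whenever $\beta_\gamma(\lambda)\ne0$.

For fixed $F$ and $\gamma$, the recursions define $\beta_\gamma$ as an analytic function on the convex set $\{\lambda\in(0,m)^n:\lambda\cdot\gamma>m\}$. It remains to show that $\beta_\gamma\not\equiv0$.

We evaluate it on the diagonal $\lambda_1=\dots=\lambda_n=\tau$, where $m/d<\tau<m$. There the recursion is summed by the kink itself, as in Brown's computation of threshold amplitudes [Br]. Put $\xi=z_1+\dots+z_n$. The factor in (4.11) becomes $m^2(|\alpha|^2-1)$. Hence the coefficients of $\mathsf A$ are those of the series $S(\xi)=a+\xi+\cdots$ that solves $m^2(\xi\partial_\xi)^2S=F'(S)$. Explicitly,
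$$S=\frac{2+\xi}{2-\xi}\quad(\phi^4),\qquad S=2\pi+4\arctan(\xi/4)\quad(\text{sine-Gordon}).$$
For $|\alpha|=j$, the factor in (4.12) becomes $m^2j(j+2\mu)$, where
$$\mu=-m^{-2}\big(d\tau^2+ik\sqrt{m^2-\tau^2}\big).$$
Hence the coefficients of $\mathsf B$ are those of $J(\xi)=\sum J_j\xi^j$, where
$$J_0=1,\qquad m^2j(j+2\mu)J_j=[\xi^j]\big((F''(S)-m^2)J\big).$$
Thus $\beta_\gamma=\frac{d!}{\gamma!}[\xi^d](SJ)$ on the diagonal. This is a rational function of $\mu$, and $\mu$ takes infinitely many values as $\tau$ varies. It suffices to show that this rational function is nonzero. For $j\ge1$,
$$J_j=\frac{[\xi^j]F''(S)}{2m^2j\mu}+O(\mu^{-2})\qquad(\mu\to\infty).\tag{4.13}$$

* For $\phi^4$ with any $d$, and for sine-Gordon with $d$ odd, $[\xi^d](SJ)\to[\xi^d]S\ne0$ as $\mu\to\infty$.
* For sine-Gordon with $d$ even, note that
$$F''(S)=1-\frac{8(\xi/4)^2}{(1+(\xi/4)^2)^2}$$
is even and all its even coefficients are nonzero. So $J$ is even, while $S-2\pi$ is odd. Hence $[\xi^d](SJ)=2\pi J_d$, which is not identically zero by (4.13).

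Thus $\beta_\gamma\not\equiv0$, and the preparation $\beta_\gamma(\lambda)\neq0$ in §4.3 is justified by (4.3).

For both equations, (4.9) is false. So some deformation has $\dot\Gamma_\gamma\ne0$, and along it $\Gamma_\gamma\neq0$ for small $s\ne0$. This proves Proposition 5. ∎

### 4.7. Proofs of Theorems A and B

Theorem A follows from Proposition 5 and Theorem D.

For Theorem B, consider the set of triples $(b,c,H)$, where $H$ is a kink. It is a separable metric space, with the $H^2$ distance between the original kinks $H/r$. The triples with $\ker L=\{0\}$ are therefore covered by countably many local branches. On each branch, Proposition 5 excludes only a nowhere dense set of coefficients.

Near a triple with $\ker L=\mathbb RY_0$, Lyapunov–Schmidt reduction turns the static equation into one smooth scalar equation $\mathcal B(\tau,b,c)=0$, with $\tau$ in a compact interval. The kernel is nontrivial exactly when also $\partial_\tau\mathcal B=0$. Choose $h\in C_c^\infty$ with $\int hHY_0\ne0$. After shrinking the neighborhood, $\partial_s\mathcal B(\tau,b,c+sh)\ne0$. By Sard's theorem, for almost every small $s$ all zeros of $\mathcal B(\cdot,b,c+sh)$ are simple. So the coefficients that admit a degenerate kink in this neighborhood form a relatively closed set with empty interior. Countably many such neighborhoods cover the degenerate triples.

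Thus, outside a meager subset of $\mathcal X$, every kink is pinned and satisfies (H1)–(H3). Theorem D gives the stated conclusions.

Finally, start from $b=c=0$, where $0$ is the lowest eigenvalue of $L$. Apply the deformation of §4.2 with $\dot V\ge0$ and $\dot V\not\equiv0$. For small $s\ne0$, the lowest eigenvalue has the sign of $s$. Each sign persists on an open set of coefficients, so both cases occur arbitrarily close to zero. ∎

## 5. Proof of Theorem C

Write $\mathsf t=\tanh x$ and $\mathsf h=\operatorname{sech}x$. For $W_0$ we have
$$H=\mathsf t,\qquad L=-\partial_x^2+4-6\mathsf h^2,\qquad W_0'''(H)=12\mathsf t.$$
The eigenvalues are $0$ and $3$. The internal mode is $\mathsf t\mathsf h$, and the resonance is $R=2-3\mathsf h^2$. A bounded solution of $Lg=(4+k^2)g$ is
$$g_k=e^{ikx}(3\mathsf t^2-3ik\,\mathsf t-1-k^2).$$
Let $W\to W_0$ along a sequence of potentials satisfying (H1). By Theorem D, it suffices to show that (H2) and (H3) eventually hold.

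**The spectrum.** Apart from $0$ and $\lambda_1^2\to3$, any eigenvalue must tend to $4$. Its eigenfunction is a multiple of both Jost solutions. These have no zeros near their respective ends, uniformly along the sequence, and they converge in $C^1_{\rm loc}$ to $R/2$. The function $R$ has exactly two zeros, both simple. So the eigenfunction has exactly two zeros. By Sturm's theorem there is at most one such eigenvalue, which we call $\lambda_2^2$.

It follows that $N=2$. Condition (H2) holds for $\nu_1\ne0$ because $\sqrt3$ is irrational. It holds for $\nu_1=0$ because $\lambda_2<m_\pm<2\lambda_2$.

**The golden rule.** The set $\mathcal R$ is either $\{2e_1\}$ or $\{2e_1,e_1+e_2,2e_2\}$, and $G_{e_i+e_j}$ is a nonzero multiple of $W'''(H)Y_iY_j$. Normalize $Y_2$ as a Jost solution. Up to nonzero constants, the three golden rule integrals converge to
$$\int\mathsf t^3\mathsf h^2g_k\quad(k^2=8),\qquad\int\mathsf t^2\mathsf hR\,g_k\quad(k^2=3+4\sqrt3),\qquad\lim_{p\downarrow0}\int\mathsf t\,\mathsf h^pR^2g_k\quad(k^2=12).$$
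The first two limits follow by dominated convergence. For the third, on each half-line the integrand is a combination of $e^{(-2\kappa\pm ik)|x|}$ with convergent coefficients, plus a uniformly exponentially decaying remainder. Here $\kappa\to0$ and $k\to\sqrt{12}$. The integrals $(2\kappa\mp ik)^{-1}$ converge, and their limits are the values given by the stated regularization.

Let $F_p=\int e^{ikx}\mathsf h^p\,dx$. Then $F_1=\pi/\cosh(\pi k/2)$ and $F_2=\pi k/\sinh(\pi k/2)$. Integration by parts gives
$$F_{p+2}=\frac{p^2+k^2}{p(p+1)}F_p,\qquad\int e^{ikx}\,\mathsf t\,\mathsf h^p=\frac{ik}pF_p.$$
Consequently,
$$\int\mathsf t\,\mathsf h^pg_k=\frac{ik(k^2+4)(1-p)}{p(p+2)}F_p,\qquad\int\mathsf h^pg_k=\frac{(k^2+1)(2-p)}{p+1}F_p.$$
The three limits are therefore
$$\frac{ik(k^2+4)(k^2-2)}{48}F_2,\qquad\frac{(k^2+1)(17-k^4)}{16}F_1,\qquad ik(k^2+4)\Big(\frac2{k^2}+\frac32-\frac{3(k^2+4)}{16}\Big)F_2.$$
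Each is nonzero at its value of $k$; the last bracket equals $-4/3$. This proves (H3), and with it the first assertion of Theorem C.

**The sextic family.** For $W_s=W_0+\frac s2(1-u^2)^3$, the masses do not depend on $s$. Differentiating $H_s'=(1-H_s^2)\sqrt{1+s(1-H_s^2)}$ at $s=0$ gives $\dot H=\frac12\mathsf t\mathsf h^2$, and hence $\dot V=(21\mathsf t^2-3)\mathsf h^2$. Therefore
$$\int\dot VR^2\,dx=\int_{-1}^1(21u^2-3)(3u^2-1)^2\,du=\frac{64}5\ne0.$$
The threshold Wronskian has a simple zero at $s=0$, so (H1) holds for all small $s\ne0$. ∎
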